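# Toda, sinh-Gordon and Tzitzéica equations: existence on the sphere and a Weyl–Kac degree formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $SU(3)$ Toda system and the sinh-Gordon mean field equation on $S^2$ are solvable for every metric, all positive weights and all non-resonant parameters, including those where the degree vanishes. We also prove compactness, and compute the Leray–Schauder degree, for the Toda system of every finite or affine Cartan matrix on every closed oriented surface. The degree is generated by a power of the Weyl–Kac denominator. For the sinh-Gordon and Tzitzéica equations this denominator is the Jacobi triple product and the quintuple product, respectively.

## 1. Results

Let $M$ be a closed connected oriented surface of area one and Euler characteristic $\chi$. Let $A=(a_{ij})$ be an $n\times n$ Cartan matrix of finite or affine type. Choose $d_i>0$ so that $(d_ia_{ij})$ is symmetric; it is then positive semidefinite. We study

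$$-\Delta u_i=4\pi\sum_j a_{ij}r_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big),\qquad \int_Mu_i=0. \tag{1}$$

The weights $h_j$ are smooth, and positive outside a finite set $\mathcal S$. In an isothermal coordinate at $p\in\mathcal S$, the weight $h_j$ is $|z|^{2\gamma_j(p)}$ times a smooth positive function, with $\gamma_j(p)\in\mathbb N_0$. The parameter $r$ is *non-resonant* if it lies in a block $\prod_i(k_i,k_i+1)$ with $k\in\mathbb N_0^n$.

The $SU(3)$ system has $A=\begin{pmatrix}2&-1\\-1&2\end{pmatrix}$. The equation

$$-\Delta u=\rho_1\Big(\frac{h_1e^{u}}{\int h_1e^{u}}-1\Big)-\rho_2\Big(\frac{h_2e^{-cu}}{\int h_2e^{-cu}}-1\Big)$$

is (1) for $(u_1,u_2)=(u,-cu)$ in two cases:

- **sinh-Gordon:** $c=1$, $A=\begin{pmatrix}2&-2\\-2&2\end{pmatrix}$, $\rho=(8\pi r_1,8\pi r_2)$.
- **Tzitzéica:** $c=2$, $A=\begin{pmatrix}2&-1\\-4&2\end{pmatrix}$, $\rho=(8\pi r_1,4\pi r_2)$.

### Previous results

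For the Liouville equation, $A=(2)$, Chen and Lin [CL] computed the degree, and Djadli [D] proved existence on every surface when $\mathcal S=\emptyset$. The natural goal is to obtain both theorems for (1).

*Existence* in positive genus is due to Battaglia, Jevnikar, Malchiodi and Ruiz [BJMR] for $SU(3)$ and sinh-Gordon, and to Jevnikar and Yang [JY] for Tzitzéica. Their method needs non-contractible curves. On the sphere, the $SU(3)$ system was solved when $\min r_i<2$ [MN, JKM] and when its degree is nonzero [MR, L1]. The latter happens in only ten blocks. The sinh-Gordon results that I know on the sphere require $\min r_i<2$ or $k_1=k_2$ [Z, J, JWY].

*The degree* for $SU(3)$ was recently found by Lee, Li, Wei, Yang and Zhang [L1, L2], who also treat non-integer sources. Partial formulas were known for $B_2$ and $G_2$ (see the references in [L1]) and for sinh-Gordon [JWY].

*Compactness* was established type by type: for the two scalar equations (see [JY]), for $A_n,B_n,C_n,G_2$ [LWYZ, LYZ], and for several affine types [CWYZ, CNY]. Nie [N] classified the local masses for all finite types, but with constant coefficients.

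### New results

**Theorem A.** *Let $M=S^2$ with any metric, let $h_1,h_2$ be smooth and positive, and let $r$ be non-resonant.*

1. *The $SU(3)$ Toda system has a solution.*
2. *The sinh-Gordon equation has a solution.*
3. *The Tzitzéica equation has a solution if $\rho_2\ge2\rho_1+8\pi$ or $\rho_1\ge2\rho_2+16\pi$.*

Together with [BJMR], parts 1 and 2 settle non-resonant existence with positive weights on all closed oriented surfaces. Part 3 is not complete. In the remaining sector I obtain only the explicit sufficient condition of §6.1.

For $\gamma\in\mathbb N_0^n$, the Weyl group $W$ acts on $\mathbb Z^n$ by
$$s_i\cdot m=m+(1+\gamma_i-(Am)_i)e_i .$$
Put $F_\gamma(x)=\sum_{w\in W}(-1)^{\ell(w)}x^{w\cdot0}$ and $F=F_0$. The Weyl–Kac formulas [K, §10.4] say that
$$F(x)=\prod_{\alpha>0}(1-x^\alpha)^{\operatorname{mult}\alpha}$$
and that $F_\gamma/F$ is the normalized character of the irreducible $\mathfrak g(A)$-module with highest weight $\gamma$.

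**Theorem B.** *For every $A$ of finite or affine type, the solutions of (1) are uniformly bounded when $r$ ranges over a compact subset of a block. The Leray–Schauder degree $\deg_k$ in the block $k$ satisfies*

$$\sum_k\deg_k\,x^k=\frac{F(x)^{\chi}}{\prod_i(1-x_i)}\prod_{p\in\mathcal S}\frac{F_{\gamma(p)}(x)}{F(x)}. \tag{2}$$

*In particular, if $\chi\le0$, then every $\deg_k\ge1$ and (1) is solvable for all non-resonant $r$.*

To my knowledge, (2) is new for every type except $A_1$ and $A_2$. For sinh-Gordon, with $q=x_1x_2$,
$$F=\prod_{j\ge1}(1-q^j)(1-x_1q^{j-1})(1-x_2q^{j-1}).$$
For Tzitzéica, with $q=x_1x_2^2$,
$$F=\prod_{j\ge1}(1-q^j)(1-x_2q^{j-1})(1-x_2^{-1}q^{j})(1-x_2^2q^{2j-1})(1-x_2^{-2}q^{2j-1}).$$

**Method.** Section 2 proves mass quantization by a holonomy estimate, in the spirit of the monodromy arguments of [LWYZ, LYZ]. Sections 3 and 4 localize the degree at the critical points of a Morse function. The local factors are identified as in Kac's proof of the character formula. A localization product formula for $SU(3)$ on bordered surfaces appears in [HWZ], and symmetry was used to compute degrees in [Li, MR].

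Sections 5 and 6 use Smith theory to show that non-existence for a single choice of data forces certain symmetric indices to vanish. We then compute those indices. For $SU(3)$, a rearrangement pushes the two components toward different meridians, which replace the two curves of [BJMR].

## 2. Quantization

Write
$$(m,m')=\sum d_ia_{ij}m_im'_j,\qquad Q_\gamma(m)=(m,m)-2\sum d_i(1+\gamma_i)m_i .$$
On the unit disc $D$, consider bounded solutions $f$ of

$$f_i=|z|^{2\gamma_i}e^{(AU)_i+\phi_i},\qquad U_j(z)=-2\int_D\log|z-w|\,f_j(w)\,dw, \tag{3}$$

with $\phi_i\in C^1(D)$. Then $f\in C^1(D)$, $U\in C^2(D)$ and $-\Delta U=4\pi f$. The *mass* of $f$ is the vector $\int f$. Put $\gamma(0)=\gamma$, and $\gamma(p)=0$ for $p\ne0$.

**Lemma 1.** *Let $(f^\nu,\phi^\nu)$ solve (3) with bounded masses. Suppose that $f^\nu\rightharpoonup\mu$ on $\bar D$ and that $\nabla\phi_i^\nu\to V_i$ locally uniformly in $D$. Let $\Sigma$ be the set of atoms of $\mu$ in $D$, and put $m(p)=\mu(\{p\})$.*

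*(a) For $p\in D$ we have $m(p)\in\mathbb N_0^n$ and $Q_{\gamma(p)}(m(p))=0$. In particular $\Sigma$ is finite.*

*(b) The sequences $f^\nu$ and $U^\nu$ are locally bounded in $D\setminus\Sigma$. If $\phi_i^\nu(0)\to-\infty$, then $f_i^\nu\to0$ locally uniformly there.*

*(c) If $\Sigma\ne\emptyset$, then $\phi_i^\nu(0)\to-\infty$ for some $i$.*

*(d) If $\mu$ is supported on $\Sigma$, then for $p\in\Sigma\setminus\{0\}$,*
$$\sum_id_im_i(p)\Big(V_i(p)+\frac{2\gamma_ip}{|p|^2}\Big)=2\sum_{p'\ne p}(m(p),m(p'))\frac{p-p'}{|p-p'|^2}.$$

*Proof.* **Step 1: a unitary module.** Let $\mathsf e_i,\mathsf f_i,\mathsf h_i$ be Chevalley generators for the transpose of $A$. Thus $[\mathsf h_j,\mathsf e_i]=a_{ij}\mathsf e_i$, $[\mathsf h_j,\mathsf f_i]=-a_{ij}\mathsf f_i$ and $[\mathsf e_i,\mathsf f_j]=\delta_{ij}\mathsf h_i$.

Fix $l$, and take the irreducible module with highest weight $\Lambda$ and highest vector $v_0$, where $\mathsf h_jv_0=\delta_{jl}v_0$. It has an inner product with $\|v_0\|=1$, orthogonal weight spaces and $\mathsf e_i^*=\mathsf f_i$ [K, Thm 11.7]. Let $N$ act by $1+\operatorname{ht}\beta$ on the weight space $\Lambda-\beta$. Then

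$$\|\mathsf e_iv\|+\|\mathsf f_iv\|+\|\mathsf h_iv\|\le C\|N^{1/2}v\|. \tag{4}$$

Indeed, weights satisfy $(\beta|\beta)\le2(\Lambda|\beta)$ [K, Prop. 11.4], and the invariant form is semidefinite on the root lattice. So Cauchy–Schwarz gives (4) for $\mathsf h_i$. By $\mathfrak{sl}_2$ theory, the norms of $\mathsf e_i$ and $\mathsf f_i$ on a weight space are at most the eigenvalue of $\mathsf h_i$ at the top of its $\alpha_i$-string, where $N$ is no larger.

We work in the space of vectors of the completion with $\|e^{sN}v\|<\infty$ for all $s$. By (4), each generator $\mathsf x$ satisfies
$$\|e^{sN}\mathsf xv\|\le C\delta^{-1/2}\|e^{(s+\delta)N}v\|,$$
locally uniformly in $s$. Consider a connection that is a linear combination of generators with $C^1$ coefficients. The $j$-th term of the Picard series for its parallel transport is $O(C^jj^{j/2}/j!)$, and likewise for a parameter derivative. So parallel transport exists and obeys the usual variation formulas.

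**Step 2: integrality.** Omit $\nu$. Put $\psi_i=\sqrt\pi\,z^{\gamma_i}e^{((AU)_i+\phi_i)/2}$, so that $|\psi_i|^2=\pi f_i$. The Toda connection $d+\omega$, with
$$\omega=\tfrac12\sum_j(\partial_zU_j\,dz-\partial_{\bar z}U_j\,d\bar z)\,\mathsf h_j+\sum_i(\psi_i\mathsf e_i\,dz-\bar\psi_i\mathsf f_i\,d\bar z),$$
is unitary. Since $\partial_z\partial_{\bar z}U_j=-\pi f_j$, its curvature is
$$\Omega=-\tfrac12\sum_i(\psi_i\,\partial_{\bar z}\phi_i\,\mathsf e_i+\bar\psi_i\,\partial_z\phi_i\,\mathsf f_i)\,dz\wedge d\bar z.$$
We have $[N,\mathsf h_i]=0$, $[N,\mathsf e_i]=-\mathsf e_i$ and $[N,\mathsf f_i]=\mathsf f_i$. Differentiating $\langle Nv,v\rangle$ and using (4), we see that for a parallel unit vector $v$, the quantity $\|N^{1/2}v\|$ grows by at most $C\int|\psi|$ along a path.

Let $R$ be a small square of side $s$ centred at $p$. Put $b=\int_{\partial R}|\psi|$, and let $\ell(y)$ be the integral of $|\psi|$ over the horizontal chord at height $y$. Cauchy–Schwarz and the mass bound give $\int(\ell+\ell^2)\,dy\le Cs$.

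Let $v(y)$ be the transport of $v_0$ around the part of $R$ below height $y$, starting from the lower left corner. Then $v'(y)$ is the integral over the chord of the transported curvature. Therefore
$$\|v'(y)\|\le C\ell(y)\,(1+b+\ell(y)).$$
So transport around $\partial R$ moves $v_0$ by at most $Cs(1+b)$.

The $\mathsf h$-part of $\omega$ alone transports $v_0$ to $\exp(2\pi\mathrm i\int_Rf_l)\,v_0$. By Duhamel's formula, the remaining part changes this by at most $Cb$. Hence
$$\operatorname{dist}\Big(\int_Rf_l,\mathbb Z\Big)\le C(s+b).$$
Given $\delta>0$, averaging and Cauchy–Schwarz provide $s\in(\delta,2\delta)$ for which $b^2$ is at most $C$ times the total mass between the squares of sides $\delta$ and $2\delta$. Letting $\nu\to\infty$ and then $\delta\to0$ gives $m_l(p)\in\mathbb Z$.

**Step 3: Pohozaev identities.** For a compactly supported smooth vector field $\xi$, expand $\sum d_i\int\operatorname{div}(f_i\xi)=0$ and symmetrize:

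$$\sum_id_i\int f_i\Big(\operatorname{div}\xi+2\gamma_i\frac{\xi\cdot z}{|z|^2}+\xi\cdot\nabla\phi_i\Big)=\iint\frac{(\xi(z)-\xi(w))\cdot(z-w)}{|z-w|^2}\,(f(z),f(w)). \tag{5}$$

Taking $\xi$ constant near $p$, and zero near $0$ and the other atoms, gives (d).

Next take $\xi=(z-p)\eta((z-p)/\varepsilon)$, with $\eta$ a cutoff equal to $1$ on the unit disc. The kernel on the right equals $1$ on $B_\varepsilon(p)^2$, vanishes unless $z$ or $w$ is within $C\varepsilon$ of $p$, and is bounded by $C\min(1,\varepsilon/|z-w|)$. Letting $\nu\to\infty$ and then $\varepsilon\to0$ gives $Q_{\gamma(p)}(m(p))=0$. This completes (a).

**Step 4: (b) and (c).** The potentials $U^\nu$ are bounded in $L^1$, so Jensen's inequality bounds $\phi_i^\nu$ locally from above. Near a point outside $\Sigma$ the mass is small. The Brezis–Merle inequality [BM] then bounds $e^{(AU^\nu)_i}$, and hence $f^\nu$, in $L^2$ near that point. This gives (b).

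For (c) we argue in the manner of [BaM]. Let $m=m(p)\ne0$. By (a), some $i$ satisfies $(Am)_i\ge2+2\gamma_i(p)$. The mean of $U_j^\nu$ on $|z-p|=s$ converges to
$$-2\int\log\max(s,|w-p|)\,d\mu_j(w)=(-2m_j+o(1))\log s\qquad(s\to0).$$
If $\phi_i^\nu(0)$ were bounded below along a subsequence, Jensen's inequality would give $\liminf_\nu\int_{|z-p|=s}f_i^\nu\ge s^{-2}$ for small $s$. By Fatou's lemma this contradicts the mass bound. ∎

## 3. Localization

Let $G$ be the mean-zero Green function of $M$, and set
$$\mathcal Gf=4\pi\int G(\cdot,y)f(y)\,dy,\qquad \Phi(u)_i=\frac{r_ih_ie^{u_i}}{\int h_ie^{u_i}},\qquad T=A\mathcal G\Phi .$$
Then (1) reads $u=Tu$, and $\deg_k$ is the fixed point index of $T$ on mean-zero $H^1$ functions.

We use the index of compact maps on closed convex sets, with its homotopy, additivity, product and commutativity properties [GD]. By commutativity, $\deg_k$ is also the index of $\Phi A\mathcal G$ on $L^\infty(M;\mathbb R^n)$. It is unchanged if $u$ is required to take values in the range of $A$. So it is the usual degree for the two scalar equations.

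In §6 we restrict to a *class*: a closed convex cone of functions, possibly a subspace, preserved by all the maps and homotopies used. Lemmas 2 and 5 and Proposition 4 hold in any class, with the same proofs.

**Lemma 2.** *The a priori bounds of Theorem B hold, and $\deg_k$ is unchanged when the $h_i$ are multiplied by smooth positive functions. For small $\lambda>0$, let $z_m$ be the index of*

$$f\longmapsto\big(\lambda h_ie^{(A\mathcal Gf)_i}\big)_i \tag{6}$$

*on $\{f:\ |\int f_i-m_i|<\frac14\text{ for all }i\}$. Then $Z=\sum z_mx^m$ satisfies*
$$\sum_k\deg_kx^k=Z(x)\Big/\prod_i(1-x_i).$$

*Proof.* Consider the fixed point problem
$$f_i=\lambda_ih_ie^{u_i},\qquad u=A\mathcal Gf,\qquad \lambda_i=\min\Big\{\lambda,\ r_i\Big/\int h_ie^{u_i}\Big\}.$$
Its solutions have mass at most $r$. In an isothermal disc, their Lebesgue densities solve (3) with $\phi_i-\log\lambda_i$ bounded in $C^2_{\rm loc}$.

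Suppose that $\lambda$ stays away from $0$ and a sequence of solutions is unbounded. By Lemma 1(b,c), some $\lambda_i\to0$ along a subsequence. Then $\int f_i=r_i$. But the limit of $f_i$ is purely atomic with integer masses, which contradicts non-resonance. The resulting bound is uniform for $r$ and the positive factors of the weights in compact families.

Jensen's inequality gives $\int h_ie^{u_i}\ge\exp\int\log h_i>0$. So for large $\lambda$ the map is $\Phi A\mathcal G$, and its index is $\deg_k$ for every $\lambda>0$.

As $\lambda\to0$, all masses approach integers by Lemma 1, and so are strictly less than the $r_i$. The solutions are then exactly the fixed points of (6) with mass near some $m\le k$, and the two maps agree near them. Thus $\deg_k=\sum_{m\le k}z_m$. ∎

**Lemma 3 (confinement).** *Let $\varphi_s$, $0\le s\le1$, be a continuous family in $C^2(\bar D)$ with $\nabla\varphi_s\ne0$ on $|z|=\frac12$. Consider solutions of (3) with a fixed mass bound, with $f_i\le1$ on $|z|\ge\frac12$, and with*
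$$\phi_i=\log\lambda+t\varphi_s+\eta_i,$$
*where $\eta_i$ lies in a fixed bounded subset of $L^\infty(D)\cap C^{1,1/2}_{\rm loc}(D)$. There is $t_0$ such that the following hold, locally uniformly in $t\ge t_0$.*

- *As $\lambda\to0$, the mass approaches $\mathbb N_0^n$ and $f\to0$ uniformly on $|z|\ge\frac12$.*
- *For $\lambda$ in a compact subset of $(0,\infty)$, the solutions are bounded in $L^\infty$.*

*The hypothesis on $\nabla\varphi_s$ is needed only on a closed subset of the circle outside which limit measures have no atoms on the circle.*

*Proof.* By Lemma 1(a–c), it suffices to show that for large $t$ no limit measure, as $\lambda\to0$, has an atom on $|z|=\frac12$. By Lemma 1(d), its atoms with $|p|\ge\frac14$ satisfy
$$t\Big(\sum_id_im_i(p)\Big)\nabla\varphi_s(p)=2\sum_{p'\ne p}(m(p),m(p'))\frac{p-p'}{|p-p'|^2}+O(1),$$
with $O(1)$ independent of $t$.

Suppose that there is an atom on the circle for a sequence $t\to\infty$. The number of atoms is bounded, so we may assume that $s$ and all the atoms converge. Sum the identity over the atoms converging to a given point of the circle. Their mutual terms cancel, so the right side stays bounded. The left side is unbounded, a contradiction. ∎

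For $\kappa\in\{-|z|^2,\ |z|^2,\ \operatorname{Re}z^2\}$, define the *local model*

$$f\longmapsto\big(\lambda|z|^{2\gamma_i}e^{(AU)_i+t\kappa}\big)_i\quad\text{on }\bar D. \tag{7}$$

Take its index on the set where $|\int f_i-m_i|<\frac14$ and $\sup_{|z|\ge1/2}|f_i|<1$ for all $i$, with first $t$ large and then $\lambda$ small. By Lemma 3 this index does not depend on these choices. Denote the three generating series by $Z_{\max}^\gamma$, $Z_{\min}$ and $Z_{\rm sad}$, with $\gamma=0$ in the last two. Each has constant term $1$: for $m=0$ the fixed points tend uniformly to zero, and we may deform $\lambda$ to $0$.

**Proposition 4.** *Let $\varphi$ be a Morse function on $M$ with a local maximum at each point of $\mathcal S$. Then $Z$ is the product of the local series of the critical points of $\varphi$.*

*Proof.* By Lemma 2 we may replace $h_i$ by $h_ie^{t\varphi}$. Around the critical points $c$, choose isothermal discs $D_c$ with disjoint closures, rescaled to unit size. After rotating and shrinking them, we have $\nabla\varphi\cdot\nabla\kappa_c>0$ on $\bar D_c\setminus\{c\}$ for the appropriate model $\kappa_c$. On the discs we use Lebesgue densities.

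Let $\mathcal O_m\subset L^\infty$ be the open set where, for all $i$, we have $|\int f_i-m_i|<\frac14$ and $\sup|f_i|<1$ outside the concentric discs of radius $\frac12$. Deform (6) in two stages.

1. Multiply it by $1-s$ outside $\bigcup D_c$. At $s=1$ we may restrict to functions supported in the discs.
2. On each disc, deform the exponent linearly to that of (7).

Lemma 3 applies on each disc throughout. Outside the discs, the potential of any $f\in\overline{\mathcal O}_m$ with $f\ge0$ is bounded, so fixed points are $O(\lambda)$ there. Thus, for $t$ large and $\lambda$ small, the fixed points in $\overline{\mathcal O}_m$ form a compact subset of $\mathcal O_m$.

At the start, $\mathcal O_m$ contains all the fixed points counted by $z_m$. Indeed, apply the summation argument of Lemma 3 in a chart around any non-critical point of $\varphi$. It shows that for large $t$ all atoms lie close to critical points.

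At the end, the map is the product of the local models, and the mass in each disc is near an integer vector. Additivity and the product property finish the proof. ∎

Suppose that a finite group of orientation-preserving isometries preserves the data and $\varphi$, and restrict to invariant functions. The same proof gives one factor for each orbit of critical points. An orbit of size $j$ contributes the local series in the class invariant under its stabilizer, evaluated at $x^j=(x_1^j,\dots,x_n^j)$.

## 4. The local series

**Lemma 5.** *Let $\sum c_mx^m$ be the series $Z_{\max}^\gamma$ in a class that is also preserved when $\lambda$ in (7) is replaced by arbitrary $\lambda_i>0$. If $c_m=0$ whenever $Q_\gamma(m)<0$, then $Z^\gamma_{\max}=F_\gamma$.*

*Proof.* Allow different $\lambda_i$. Apply (5) on $\bar D$ with $\xi=z$, keeping the boundary term. A fixed point of mass $\sigma$ satisfies

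$$Q_\gamma(\sigma)+2t\sum_id_i\int|z|^2f_i=-\sum_id_i\int_{\partial D}f_i\le0. \tag{8}$$

Hence $c_m=0$ also when $Q_\gamma(m)>0$.

We claim that the sum of $c_m$ along each coordinate line is zero. Fix $i$ and the $m_j$ for $j\ne i$, and let
$$\mathcal U=\Big\{f:\ \Big|\int f_j-m_j\Big|<\tfrac14\text{ for }j\ne i\Big\}.$$
Since $a_{ii}>0$, (8) bounds the masses of all fixed points in $\overline{\mathcal U}$, independently of $t$ and of the $\lambda_j$. It then bounds their mass in $|z|\ge\frac14$ by $C/t$.

Fix $t$ large. Jensen's inequality gives $\int f_i\ge c\lambda_i$, so for some large $\Lambda_0$ there is no fixed point with $\lambda_i=\Lambda_0$. When all $\lambda_j\le\Lambda_0$, the Brezis–Merle argument of Lemma 1(b) gives $f_j\le C\lambda_j$ on $\frac12\le|z|\le1$.

Now keep $\lambda_j=\lambda$ small for $j\ne i$, and raise $\lambda_i$ from $\lambda$ to $\Lambda_0$. By Lemma 1(a,b), the masses with $j\ne i$ stay near integers, so no fixed point meets $\partial\mathcal U$. By Lemma 1(c), the fixed points stay bounded. The index on $\mathcal U$ is $\sum_{m_i}c_m$ at the start and $0$ at the end. This proves the claim.

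Extend $c$ by zero to $\mathbb Z^n$. We have
$$Q_\gamma(m+se_i)=Q_\gamma(m)+2d_is\,\big(s+(Am)_i-1-\gamma_i\big).$$
So if $Q_\gamma(m)=0$, the zeros of $Q_\gamma$ on this line are $m$ and $s_i\cdot m$. The claim therefore gives $c_{s_i\cdot m}=-c_m$.

If $c_m\ne0$, the whole $W$-orbit of $m$ thus lies in $\mathbb N_0^n$. Choose $m$ in this orbit with $\sum m_j$ minimal. Then $(Am)_i\le1+\gamma_i$ for every $i$, and so $0=Q_\gamma(m)\le-\sum d_im_i$. Hence $m=0$. Since $c_0=1$ and $W$ acts freely on the orbit of $0$, the series is $F_\gamma$. ∎

We use one standard fact [IV]. Let $S^1$ act continuously by linear isometries on a Banach space. Then the index of an equivariant compact map on an invariant open set equals the index of its restriction to the fixed subspace. (After an equivariant finite-dimensional approximation, the two are congruent modulo every large prime.)

**Proof of Theorem B.** Apply this fact to rotations acting on $C(\bar D;\mathbb R^n)$. It shows that $Z_{\max}^\gamma$ and $Z_{\min}$ can be computed on radial functions. The same is true of their versions invariant under a finite rotation group.

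A radial limit measure can have an atom only at the origin. So Lemmas 1(a) and 5 give $Z_{\max}^\gamma=F_\gamma$. For the same reason, Lemma 3 applies to $\varphi_s=(2s-1)|z|^2$ in the radial class, and gives $Z_{\min}=F$.

On $S^2$, compare a Morse function with two critical points to one with an additional maximum and saddle. Proposition 4 gives $F^2=F^3Z_{\rm sad}$, so $Z_{\rm sad}=1/F$. On a general $M$ it then gives
$$Z=F^{\chi-|\mathcal S|}\prod_{p\in\mathcal S}F_{\gamma(p)},$$
and Lemma 2 yields (2). Finally, $1/F$ and $F_\gamma/F$ have nonnegative coefficients and constant term $1$. So $\deg_k\ge1$ when $\chi\le0$. ∎

## 5. From symmetric indices to arbitrary data

Assume $\mathcal S=\emptyset$. Give the range of $A$ the inner product $\langle Am,v\rangle=\sum d_im_iv_i$. Let $H$ be the space of mean-zero $H^1$ functions with values in this range, with $\|u\|^2=\frac1{4\pi}\int\langle\nabla u,\nabla u\rangle$. Then $T$ is the gradient of the convex function
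$$\Psi(u)=\sum d_ir_i\log\int h_ie^{u_i}.$$
Put $J_\sigma=\frac12\|u\|^2-\sigma\Psi$ and $J=J_1$. For a closed convex cone $\mathcal K\subset H$ with $T\mathcal K\subset\mathcal K$, define
$$\mathcal H(\mathcal K)=H_*\big(\mathcal K,\ \mathcal K\cap\{J<-L\}\big),\qquad L\gg1.$$

**Proposition 6.** *Let $r$ be non-resonant.*

*(a) $\mathcal H(\mathcal K)$ does not depend on large $L$. Moreover, $\mathcal H(H)$ does not depend on the weights, and it vanishes if (1) has no solution.*

*(b) $\mathcal H(\mathcal K)$ is finitely generated, and its Euler characteristic is the index of $T$ in $\mathcal K$.*

*(c) Let $p$ be prime, and let $\mathbb Z_p$ act orthogonally on a subspace $\mathcal K$, preserving $J$. If $\mathcal H(\mathcal K;\mathbb F_p)=0$, then $\mathcal H(\mathcal K^{\mathbb Z_p};\mathbb F_p)=0$.*

*Proof.* **A deformation.** We use a discrete variant of Lucia's deformation [Lu]. Choose $\varepsilon>0$ so that $\sigma r$ stays in the same block for $\sigma\in I=[1-\varepsilon,1]$. By Theorem B, the set
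$$\mathcal C=\{u\in\mathcal K:\ u=\sigma Tu\text{ for some }\sigma\in I\}$$
is compact. Let $\Theta u$ be the point of the segment $\{\sigma Tu:\sigma\in I\}$ nearest to $u$. The map $\Theta:\mathcal K\to\mathcal K$ is continuous and compact on bounded sets, and its fixed set is $\mathcal C$.

Convexity of $\Psi$ gives

$$J_\sigma(v)\le J_\sigma(u)+\tfrac12\|v-\sigma Tu\|^2-\tfrac12\|u-\sigma Tu\|^2. \tag{9}$$

The nearest-point property gives $\|\Theta u-\sigma Tu\|^2\le\|u-\sigma Tu\|^2-\|u-\Theta u\|^2$. Hence, for all $\sigma\in I$ and $\tau\in[0,1]$,

$$J_\sigma\big((1-\tau)u+\tau\Theta u\big)\le J_\sigma(u)-\tfrac\tau2\|u-\Theta u\|^2. \tag{10}$$

Take $L$ with $|J_\sigma|<L$ on $\mathcal C$ for $\sigma\in I$. Inside $\mathcal K$, define the open sets
$$Y=\{J<-L\},\qquad X=Y\cup\{J_{1-\varepsilon}<L\}.$$
Since $J_{1-\varepsilon}-(1-\varepsilon)J=\frac\varepsilon2\|u\|^2$, the set $X\setminus Y$ is bounded. By the same identity and (10), along each $\Theta$-orbit either $J\to-\infty$, or the orbit is bounded and accumulates on $\mathcal C$.

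**Proof of (a).** Every orbit enters $X$, and every orbit starting in $Y$ has $J\to-\infty$. Our sets are open and preserved by the homotopy (10), so compact sets enter them in a bounded number of steps. Therefore $\mathcal H(\mathcal K)\cong H_*(X,Y)$, and the inclusions between very low sublevels are homology isomorphisms.

Changing the weights changes $J$ by a bounded amount. The two families of sublevels are then interleaved, so $\mathcal H(H)$ is unchanged. If (1) has no solution, then $\mathcal C=\emptyset$ for small $\varepsilon$. Every orbit then enters $Y$, and $\mathcal H(H)=0$.

**A finite model.** Let $B$ be an open ball about $0$ containing the closure of $X\setminus Y$. Put $X'=X\cap B$ and $Y'=Y\cap B$. The inclusion $(X',Y')\subset(X,Y)$ is an excision.

The closures $K_X$ of $\Theta X'$ and $K_Y$ of $\Theta Y'$ are compact subsets of $X$ and $Y$. To see this, suppose $\Theta u_j\to v$. Either (10) gives a definite decrease along a subsequence, or $v\in\mathcal C$. In the second case $v\in X$ and $J(v)>-L$.

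Choose a Schauder projection $\pi$ of $K_X$ into a finite-dimensional convex polytope $\Pi\subset\mathcal K$, very close to the identity, and put $g=\pi\Theta$. In a fine triangulation of $\Pi$, choose subcomplexes $Y_0\subset X_0$ such that:

- $X_0\subset X$ is a neighbourhood of $\pi K_X$ in $\Pi$;
- $Y_0\subset Y$ is a neighbourhood of $\pi K_Y\cup(X_0\setminus B)$ in $X_0$.

By (10), the composite

$$(X',Y')\xrightarrow{\ g\ }(X_0,Y_0)\subset(X,Y) \tag{11}$$

is homotopic to the excision. So $H_*(X,Y)$ is a direct summand of the finitely generated group $H_*(X_0,Y_0)$.

**Proof of (b).** The map $g$ induces a self-map of $X_0/Y_0$ that is constant near the base point. By (11), its reduced Lefschetz number is the Euler characteristic of $H_*(X,Y)$. By the Lefschetz–Hopf theorem, this is the total index of its other fixed points.

On $B$, the quantity $\|u-\Theta u\|$ is bounded below outside any neighbourhood of $\mathcal C$. So, for $\pi$ close to the identity, the fixed points of the linear homotopy from $g$ to $\Theta$ stay near $\mathcal C$. The total index is therefore that of $\Theta$. The linear homotopy from $\Theta$ to $T$ has all its fixed points in $\mathcal C$, which gives (b).

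**Proof of (c).** All the choices above can be made equivariantly, using an invariant net for $\pi$ and barycentric subdivisions. For the finite pair $(X_0,Y_0)$, restriction to the fixed set is an isomorphism in mod $p$ Borel cohomology in all large degrees $j$ [Br, Ch. VII]. By (11), the restriction map of $(X,Y)$ is a retract of this map, so it is also an isomorphism. Its source vanishes if $H_*(X,Y;\mathbb F_p)=0$. Its target is $\bigoplus_{i\le j}H^i(X^{\mathbb Z_p},Y^{\mathbb Z_p};\mathbb F_p)$. ∎

## 6. Proof of Theorem A

By uniformization, adding a fixed smooth function to $u$ turns (1) into the same problem on the round sphere, with different positive weights. Suppose that there is no solution. By Proposition 6(a),

$$\mathcal H(H)=0\quad\text{for the round metric and }h_1=h_2=1. \tag{12}$$

We use these data from now on. Let $y_1,y_2,y_3$ be the standard coordinates on $S^2$.

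### 6.1. The Klein four-group

Let $\Gamma$ be the group generated by the half-turns about the coordinate axes. Apply Proposition 6(c) twice with $p=2$, and then 6(b). This shows that the index $\deg_k^\Gamma$ of $T$ in $H^\Gamma$ vanishes.

We compute this index with $\varphi=y_1^4+y_2^4+y_3^4$. Its maxima form three orbits of size two. Its saddles form three free orbits, and its minima form two. So $Z^\Gamma=F(x^2)^3/F(x^4)$.

Put $P(w)=(1+w)^2/(1-w)$ and $K_i=\lfloor k_i/2\rfloor$. By Lemma 2, $(-1)^{K_1+K_2}\deg^\Gamma_k$ is the coefficient of $a^{K_1}b^{K_2}$ in
$$E(a,b)=\frac1{(1+a)(1+b)}\prod_{\alpha=(\alpha_1,\alpha_2)>0}P\big((-1)^{\alpha_1+\alpha_2-1}a^{\alpha_1}b^{\alpha_2}\big).$$
(All roots have multiplicity one here.) **Thus a solution exists whenever this coefficient is nonzero.**

*Sinh-Gordon.* Put $q=ab$ and $(w)_\infty=\prod_{j\ge0}(1-wq^j)$. Kronecker's identity, a case of Ramanujan's ${}_1\psi_1$ sum [GR, §5.2], reads
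$$\frac{(q)_\infty^2(-a)_\infty(-b)_\infty}{(-q)_\infty^2(a)_\infty(b)_\infty}=1+2\sum_{l\ge1}\frac{a^l+b^l}{1+q^l}.$$
Consequently
$$E=(-aq)_\infty(-bq)_\infty\Big[(-q)_\infty+2\sum_{l\ge1}(a^l+b^l)\prod_{j\ge1,\ j\ne l}(1+q^j)\Big].$$
All three factors have nonnegative coefficients and constant term $1$. The bracket contains every $q^j$, and every $a^lq^j$ with $j\ne l$. The monomial $a^lq^l$ arises as $aq^l\cdot a^{l-1}$. By symmetry in $a$ and $b$, every coefficient of $E$ is positive. This proves part 2.

*Tzitzéica.* With $q=ab^2$, the root monomials are $q^j$, $bq^{j-1}$, $q^j/b$ and $b^{\pm2}q^{2j-1}$, for $j\ge1$. Remove from $E$ the factor
$$\frac{1+b}{1-b}=1+2b+2b^2+\cdots.$$
In the remainder, the coefficient of $a^{K_1}$ is a polynomial in $b$ of degree at most $4K_1$. So for $K_2>4K_1$, the coefficient we want is twice the value of that polynomial at $b=1$. Using $P(w)P(-w)=1-w^2$, this value is the coefficient of $a^{K_1}$ in
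$$\frac1{1+a}\prod_{j\ge1}(1+a^j)^3(1-a^{4j-2})=\prod_{j\ge1}(1+a^j)^2(1+a^{2j+1}),$$
which is positive.

Similarly, for $K_1>K_2$, remove $\frac{1+a}{1-a}$ and set $a=1$. We obtain twice the coefficient of $b^{K_2}$ in
$$\frac1{1+b}\prod_{j\ge1}(1+b^{4j-2})^2(1+b^{4j})^3.$$
The product is a series in $b^2$ with nonnegative coefficients and constant term $1$, so this coefficient is nonzero. Since $K_1=\lfloor\rho_1/16\pi\rfloor$ and $K_2=\lfloor\rho_2/8\pi\rfloor$, part 3 follows.

*$SU(3)$ with $k_1k_2=0$.* Here $E(a,0)=\frac{1+a}{1-a}$ and $E(0,b)=\frac{1+b}{1-b}$ have no vanishing coefficients. This proves part 1 in these blocks.

### 6.2. A cone for $SU(3)$

Let $z=|z|e^{\mathrm i\theta}$ be the stereographic coordinate. Let $\mathcal K$ consist of the pairs $(v_1,v_2)$ such that, on almost every latitude circle, $v_1$ and $-v_2$ are nondecreasing functions of $\cos3\theta$. We use this definition both for potentials and for densities.

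On $\mathbb Z_3$-invariant functions, the kernel of $\mathcal G$ is $-\frac23\log|z^3-w^3|$ plus terms depending only on $|z|$ and $|w|$. This kernel is symmetric decreasing in $3(\arg z-\arg w)$. Convolutions of symmetric decreasing functions are symmetric decreasing, and $a_{12},a_{21}<0$. Hence $A\mathcal G$ preserves $\mathcal K$, and so does $\Phi$.

**Lemma 7.** *The map $\mathcal H(\mathcal K)\to\mathcal H(H^{\mathbb Z_3})$ is injective, with any coefficients.*

*Proof.* Take $d_i=1$. For densities $f\ge0$ of mass $r$, put
$$\mathcal L(u,f)=\tfrac12\|u\|^2+\sum_i\int f_i\big(\log(f_i/r_i)-u_i\big).$$
Its minimum over $f$ is $J(u)$, attained at $f=\Phi(u)$. Its minimum over $u$, attained at $u=A\mathcal Gf$, is
$$\mathcal F(f)=\sum_i\int f_i\log(f_i/r_i)-\int f_1\mathcal Gf_1-\int f_2\mathcal Gf_2+\int f_1\mathcal Gf_2.$$
Thus $J(A\mathcal Gf)\le\mathcal F(f)$ and $\mathcal F(\Phi u)\le J(u)$.

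For $\mathbb Z_3$-invariant $f$, let $f^*\in\mathcal K$ be obtained by rearranging each component on each latitude circle. The map $f\mapsto f^*$ is continuous in $L^2$, and it preserves masses and entropies.

The rearrangement inequality on the circle [BT] states that, for a symmetric decreasing kernel $\mathsf k$, the integral $\iint g(\theta)\mathsf k(\theta-\theta')g'(\theta')$ does not decrease when $g$ and $g'$ are replaced by their symmetric decreasing rearrangements. Apply it in the variable $3\theta$ to each pair of latitudes. It shows that $\int f_i\mathcal Gf_i$ does not decrease. Applied to the symmetric decreasing kernel $-\mathsf k(\cdot+\pi)$, it shows that $\int f_1\mathcal Gf_2$ does not increase. Hence $\mathcal F(f^*)\le\mathcal F(f)$.

So $u\mapsto A\mathcal G\big((\Phi u)^*\big)$ maps $H^{\mathbb Z_3}$ continuously into $\mathcal K$ without increasing $J$. On $\mathcal K$ this map equals $T$. By (9), the linear homotopy from the identity to $T$ does not increase $J$. We have therefore found a left inverse on homology. ∎

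By (12), Proposition 6(c) with $p=3$, Lemma 7 and Proposition 6(b), the index $\deg_k^{\mathcal K}$ of $T$ in $\mathcal K$ vanishes.

**Lemma 8.**
$$\sum_k\deg_k^{\mathcal K}x^k=\frac{(1-x_1)(1-x_2)(1-x_1x_2)^2}{(1-x_1^3)(1-x_2^3)}.$$

*Proof.* We adapt Proposition 4 to a function $\varphi(y_3)$ with nondegenerate maxima at the poles and nondegenerate critical latitudes.

Assign two small polar discs to both components. On each critical latitude, take small round discs in the coordinate $\log z$, centred at the points with $\cos3\theta=1$ for component 1 and at the points with $\cos3\theta=-1$ for component 2. In the definition of $\mathcal O_m$ and in stage 1, use for each component only its own discs. These cutoffs preserve $\mathcal K$.

By monotonicity, away from the poles the atoms of each component lie on that component's own meridians. On a non-polar disc the other component is at most $1$, so its potential is absorbed into $\eta$ in Lemma 3. That lemma then applies with $A=(2)$.

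Write the coordinate on such a disc as $\zeta_1+\mathrm i\zeta_2$, with the meridian at $\zeta_2=0$. In stage 2, deform $\varphi$ to $-\zeta_1^2-\zeta_2^2$ on a latitude of maxima, and to $\zeta_1^2-\zeta_2^2$ on a latitude of minima. The gradient never vanishes where the meridian meets $|\zeta|=\frac12$, which is all that Lemma 3 requires. The original and the model exponents are both symmetric decreasing in $\zeta_2$, so the class is preserved. On the polar discs it is preserved by the kernel computation above. We obtain
$$Z^{\mathcal K}=Z_{\rm pole}(x)^2\prod_{\text{critical latitudes}}B_\pm(x_1^3)B_\pm(x_2^3).$$
Here $B_+$ and $B_-$ are the scalar local series in the symmetric decreasing class, for latitudes of maxima and of minima respectively.

For $A=(2)$, the form $Q_0(m)=2m(m-1)$ is never negative on integers. So Lemma 5 gives $B_+(w)=1-w$.

For $SU(3)$, the only integer point with $Q_0<0$ is $(1,1)$. A $\mathbb Z_3$-invariant limit of this mass would be a single atom at the pole, which Lemma 1(a) forbids. So Lemma 5 gives
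$$Z_{\rm pole}=F=(1-x_1)(1-x_2)(1-x_1x_2).$$

Finally, $\varphi=y_3^2$ has one latitude of minima, while $\varphi=y_3^4-y_3^2$ has two latitudes of minima and one of maxima. Both give the same $Z^{\mathcal K}$, so $B_+B_-=1$. Hence $Z^{\mathcal K}=F^2/\big((1-x_1^3)(1-x_2^3)\big)$, and Lemma 2 finishes the proof. ∎

The numerator in Lemma 8 equals
$$1-x_1-x_2-x_1x_2+2x_1^2x_2+2x_1x_2^2-x_1^2x_2^2-x_1^3x_2^2-x_1^2x_2^3+x_1^3x_2^3.$$
Each nonzero class of exponents modulo $3$ occurs exactly once. The zero class occurs twice, both times with coefficient $+1$. If $k_1,k_2\ge1$, every exponent in this list that is congruent to $k$ is at most $k$. Hence $\deg_k^{\mathcal K}\ne0$, a contradiction. Together with §6.1, this proves part 1 and completes the proof of Theorem A. ∎
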